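\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{assumption}{A Priori Assumption}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial_\alpha}
\newcommand{\dd}{\mathrm d}
\newcommand{\W}{\mathbf W}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\p}{\mathsf p}
\newcommand{\kk}{\mathsf k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tU}{\tilde U}

\title{Long Time Existence and the Modulation Approximation for the 2D Full Water Wave Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two dimensional gravity water waves of infinite depth. For every $\kappa>0$, we prove that data of size $\delta$ in a sufficiently regular Sobolev space, with no localization, generate solutions for times $\delta^{-9+\kappa}$. The best earlier bound was $\delta^{-6}$, and the conjectured time scale was $\delta^{-8}$. Wave packets of amplitude $\epsilon$ therefore exist for times $\epsilon^{-9/2+\kappa}$. We justify the nonlinear Schr\"odinger approximation for envelopes in $L^2$. For envelopes in $H^1$ we show that the solution remains a wave packet up to times $\epsilon^{-3+\kappa}$, follows the Schr\"odinger flow on every subinterval of length $O(\epsilon^{-2})$, and nearly conserves its Zakharov--Shabat spectrum.
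\end{abstract}

\maketitle

\section{Introduction}

Consider an inviscid, incompressible, irrotational fluid in two dimensions, lying below a free surface. We take the depth to be infinite, normalize gravity to $1$ and neglect surface tension. Map the lower half plane conformally onto the fluid. Let $\alpha+W(\alpha,t)$ be the resulting parametrization of the surface, and let $Q(\alpha,t)$ be the trace of the complex velocity potential. Both $W$ and $Q$ are \emph{holomorphic}, meaning that their Fourier transforms are supported in $(-\infty,0]$. Let $H$ be the Hilbert transform, $P=\frac12(I-iH)$ and $\bar P=I-P$. By \cite{HIT}, Euler's equations become
\begin{equation}\label{ww}
W_t+b(1+W_\alpha)=\bar R,\qquad Q_t+bQ_\alpha-iW=\bar P|R|^2,
\end{equation}
where $R=Q_\alpha/(1+W_\alpha)$ and $b=2\Re P[R/(1+\bar W_\alpha)]$. We measure $U=(W,Q)$ in the norm $\|U\|_{\HH^s}^2=\|W\|_{H^s}^2+\||D|^{1/2}Q\|_{H^s}^2$.

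A wave packet is a solution for which, to leading order,
\begin{equation}\label{packet}
W\approx Q\approx\epsilon B\big(\epsilon(\alpha-t/2),\epsilon^2t\big)e^{i(t-\alpha)} .
\end{equation}
The carrier wave number has been scaled to $1$. Zakharov \cite{Za} found formally that the envelope $B(X,T)$ solves the focusing equation (NLS)
\begin{equation}\label{nls}
iB_T+\tfrac18B_{XX}+\tfrac12|B|^2B=0 .
\end{equation}
Totz and Wu \cite{TW} proved this. For $B(0)\in H^{s+7}$, $s\ge6$, and data within $O(\epsilon^{3/2})$ of the packet, they showed that the solution exists and stays within $O(\epsilon^{3/2})$ of the packet for $t\le\mathscr T\epsilon^{-2}$. Ifrim and Tataru \cite{IT1} allowed $B(0)\in H^3$ and perturbations of size $O(\epsilon^{1+})$ on the same time scale. For finite depth see \cite{Du}.

A wave packet has Sobolev norm $\delta\approx\epsilon^{1/2}$, and it is large in the weighted norms used for localized data. Its lifespan is thus a question about small nonlocalized data. The known bounds are $\delta^{-2}$ \cite{HIT}, $\delta^{-3}$ \cite{Wu2}, $\delta^{-4}$ \cite{Zh}, and $\delta^{-6}$, due to Deng, Ionescu and Pusateri \cite{DIP}. The last gives existence for times $\epsilon^{-3}$, without describing the envelope. Ifrim and Tataru \cite{IT3} conjectured the lifespan $\delta^{-8}$ for one dimensional flows with a conservative cubic nonlinearity, and proved it for Schr\"odinger type equations. The recent paper \cite{IPT} points out that this is the relevant conjecture for \eqref{ww}, and leaves that case to future work.

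We prove the following.
\begin{itemize}
\item All data of size $\delta$ in $\HH^s$, $s=s(\kappa)$, give solutions for times $\delta^{-9+\kappa}$ (Theorem \ref{life}). In particular the conjecture holds for \eqref{ww} at high regularity, and the true time scale is longer.
\item The NLS approximation holds for $B(0)\in L^2$ and for all perturbations of size $o(\epsilon^{1/2})$, that is, smaller than the packet (Theorem \ref{mod}(1)).
\item For $B(0)\in H^1$ and perturbations of size $O(\epsilon^{3/2})$, the solution remains a packet governed by NLS for times $\epsilon^{-3+\kappa}$ (Theorem \ref{mod}(2)). The time $\epsilon^{-3}$ is the one at which third order dispersion, absent from \eqref{nls}, becomes visible.
\end{itemize}
Unlike \cite{TW,IT1,DIP}, we require the data to lie in a Sobolev space of very high order. We compare with a single solution of \eqref{nls} only on bounded intervals of $T$, placed anywhere in $[0,\epsilon^{-1+\kappa}]$. We do not claim that the exponent $9$ is optimal.

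The proof separates the loss of derivatives from the long time analysis. In \S\S2--4 we allow such losses. We use Wu's change of variables \cite{Wu1}, in a polynomial form close to that of \cite{HIT,IT1}. It makes the quartic integrability of \cite{DZ,Wu2,DIP} explicit. Strichartz estimates on intervals of length $\delta^{-4}$ are used as in \cite{Zh,DIP}. The interaction Morawetz estimate, with translations and corrected densities, follows the approach of \cite{PV,IT2,IT3}. To pass the conjectured time we exhibit cancellations in the quintic and sextic energy fluxes. The sextic one is deduced from exact conservation of energy.

In \S5 we recover the lost derivatives. Short waves travel more slowly than long ones, so they can be controlled by a weight built from the local conservation laws of the long waves. This is a version of Alinhac's ghost weight \cite{Al}; related Morawetz ideas for water waves appear in \cite{AIT,IPT}. The theorems are then proved in \S\S6--7.

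\section{Reduction to a Cubic System}

Put $\W=W_\alpha$, $Y=\W/(1+\W)$, $D_t=\partial_t+b\pa$, and
\[
a=2\Re\big(i\bar P[\bar RR_\alpha]\big),\qquad M=2\Re\bar P[\bar RY_\alpha-R_\alpha\bar Y].
\]
We recall from \cite[\S1]{HIT} the identities
\begin{equation}\label{hit}
\begin{gathered}
D_t\W=(1+\W)\big(M-(1-\bar Y)R_\alpha\big),\qquad 1+iD_tR=(1+a)(1-Y),\\
b_\alpha=2\Re\big((1-\bar Y)R_\alpha\big)-M .
\end{gathered}
\end{equation}
By \cite[Theorem 1]{HIT}, the problem is locally well-posed for $(\W,R)\in\HH^n$, $n\ge1$, and solutions can be continued while $\|U\|_{\HH^3}$ stays small. By approximation it suffices to prove our estimates for smooth solutions.

Let $\langle U,U'\rangle=\int W\bar W'+(|D|Q)\bar Q'$. The energy $\E=\langle U,U\rangle+2\int(\Im W)^2\Re\W$ is conserved. The operator $\Theta(W,Q)=(iQ_\alpha,W)$ is symmetric, $\Theta^2=|D|$, and the linearization of \eqref{ww} at $0$ is $U_t=i\Theta U$.

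With $\chi=2\Re W$, define $\tU=(\tilde W,\tilde Q)$ by
\begin{equation}\label{nf}
(\tilde W,Q')=P\Big(U+\sum_{m=1}^3\frac{(-1)^m}{m!}\pa^{m-1}(\chi^mU_\alpha)\Big),\qquad
\tilde Q=Q'-\tfrac i2P\big[|Q'_\alpha|^2Q'_\alpha\big].
\end{equation}
Write $\tU_t=i\Theta\tU+(F_0,F_{-1})$ and $F_{j+2}=i\pa F_j$. Set
\[
v_\pm=\tfrac12(\tilde W\pm|D|^{1/2}\tilde Q),\qquad u_j=|D|^{j/2}\big(v_++(-1)^jv_-\big),\quad j\ge0 .
\]
Then $u_0=\tilde W$, $u_1=i\tilde Q_\alpha$, and
\begin{equation}\label{jets}
\pa u_j=-iu_{j+2},\qquad\partial_tu_j=iu_{j+1}+F_j .
\end{equation}
We denote by $\dd$ the time derivative along the linear flow, so that $\dd u_j=iu_{j+1}$.

Fix a small $\theta>0$. The letter $c$ denotes a number of lost derivatives. It may depend on $\theta$ and grow from line to line, but it never depends on the regularity indices $n$ and $N$. Implicit constants may depend on everything except $\delta$. Through \S4 we make the following

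\begin{assumption}
$U$ is a smooth solution on $[0,T_0]$ with $\|U(t)\|_{\HH^{n+c}}\le\delta$, where $c$ is large enough and $\delta$ is small enough. We fix $T_*\ge\max(T_0,\delta^{-6})$.
\end{assumption}

We call $n$ the \emph{level}. With $f^h=f(\cdot+h)$, we write
\[
\|u\|_p=\sum_\pm\|v_\pm\|_{W^{n+c,p}},\qquad
\B_h=\sum_{j,l\le2n+c}\|\dd(u_j\bar u_l^h)\|_{L^2}.
\]

\subsection{Multilinear Expressions}

The Calder\'on commutators are
\[
C_k(g_1,\dots,g_k;f)(\alpha)=\frac1\pi\,\mathrm{p.v.}\!\int\prod_{i=1}^k\Big(\int_0^1g_i(\alpha-\vartheta h)\,d\vartheta\Big)f(\alpha-h)\frac{dh}h,\qquad C_0=H .
\]
Let $\M$ be an $m$-linear operator composed of products and the $C_k$. It is \emph{elementary} if only products and $H$ occur. Fix signs $\varepsilon_1,\dots,\varepsilon_m$, write $u^+=u$ and $u^-=\bar u$, and put
\[
\M[\tau_1^{j_1}\cdots\tau_m^{j_m}]=\M(u_{j_1}^{\varepsilon_1},\dots,u_{j_m}^{\varepsilon_m}).
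\]
Extend this linearly to polynomials $\p(\tau)$. Finite sums of terms $\M[\p]$ are \emph{expressions} of degree $m$, and the $j_i$ are their \emph{indices}. By the product rule,
\begin{equation}\label{symb}
\dd\M[\p]=\M[i\Omega\p],\quad\pa\M[\p]=\M[-i\Xi\p],\qquad
\Omega=\sum\varepsilon_i\tau_i,\quad\Xi=\sum\varepsilon_i\tau_i^2 .
\end{equation}
A \emph{form} is the integral of an expression whose last operation is a product. An expression is \emph{null} if each of its polynomials has a factor $\tau_i-\tau_j$. It is \emph{doubly null} if each has a factor $(\tau_i-\tau_j)(\tau_k-\tau_l)$ with $i,j,k,l$ distinct.

Suppose the indices are at most $2n+c$. By the Appendix, an expression $Z$ of degree $m$ is $O(\|u\|_{mp}^m)$ in $L^p$ for $1<p<\infty$. If its last operation is a product, the same holds for $p=1$, and moreover
\begin{equation}\label{null}
\int_0^t\|Z\|_{L^1}\lesssim\delta^{20}t+\delta^{-\theta}\sup_h\int_0^t
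\begin{cases}\B_h\|u\|_{2m-4}^{m-2}&\text{if $Z$ is null, }m\ge5,\\[2pt]
\B_h^2\|u\|_\infty&\text{if $Z$ is doubly null, }m=5.\end{cases}
\end{equation}

Every quantity built from $W$ and $Q_\alpha$ by products, $H$, $\pa$, conjugation and the factor $(1+\W)^{-1}$ is a finite sum of elementary expressions, up to an error $O(\delta^{30})$ in $H^{n+c}$. Indeed, we expand $(1+\W)^{-1}$ to finite order and invert \eqref{nf} by finitely many iterations. Each step costs a bounded number of derivatives, and $H^{n+c}$ is an algebra preserved by $H$. This applies to $U-\tU$ and to $F_0,F_{-1}$. We write $F_j^{(m)}$ for the part of $F_j$ of degree $m$, and $\V_m$ for the derivation with $\V_mu_j=F_j^{(m)}$.

\subsection{The Cubic and Quartic Terms}

\begin{lemma}\label{cubic}
We have $F_j^{(2)}=0$ and $F_j^{(3)}=P\C_j$, where $\C_{j+2}=i\pa\C_j$ and, with $\beta_2=\Re(u_1\bar u_2)+\frac12H\dd|u_1|^2$,
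\begin{align*}
\C_0&=i\beta_2u_2-i|u_2|^2u_1+iu_0\pa\bar P\dd|u_1|^2-\tfrac12\pa(|u_1|^2u_1),\\
\C_{-1}&=i\beta_2u_1-u_0\pa\bar P|u_1|^2-\tfrac12\dd(|u_1|^2u_1).
\end{align*}
Moreover $F_0^{(4)}$ and $F_{-1}^{(4)}$ can be written as expressions all of whose indices are at least $1$.
\end{lemma}

\begin{proof}
Let $y=\alpha+\chi(\alpha)$, and let a hat indicate a function of $y$. By Lagrange's inversion formula, $(\tilde W,Q')$ is the Taylor polynomial of degree four of $P\hat U$. So we may compute the terms of degree at most four from the equations for $\hat U$.

Let $P_\alpha,H_\alpha$ be the operators $P,H$ of the variable $\alpha$, transported to $y$. Then \eqref{ww} gives $D_ty=\beta:=2\Re P_\alpha[R\bar Y]$. Also
\[
R=\frac{\hat Q_y}{1-\overline{\hat W_y}},\qquad Y=\frac{\hat W_y}{1-\overline{\hat W_y}},\qquad R(1-\bar Y)=(1-|Y|^2)\hat Q_y .
\]
Since $\bar R-b=-R(1-\bar Y)+\bar P_\alpha[\bar RY-R\bar Y]$, the system becomes
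\begin{equation}\label{yeq}
\begin{aligned}
\hat W_t+\hat Q_y&=-\beta\hat W_y+|Y|^2\hat Q_y+\bar P_\alpha[\bar RY-R\bar Y],\\
\hat Q_t-i\hat W&=-\beta\hat Q_y+\bar P_\alpha|R|^2 .
\end{aligned}
\end{equation}
Expanding the kernel of $H_\alpha$ gives
\begin{equation}\label{Ha}
H_\alpha f=\sum_{k\ge0}C_k\big(\hat\chi_y,\dots,\hat\chi_y;(1-\hat\chi_y)f\big)=Hf+[H,\hat\chi]f_y+\cdots .
\end{equation}
Hence $P\bar P_\alpha f=-P[\hat W\bar Pf_y]+\cdots$. Apply $P$ to \eqref{yeq}. The quadratic terms vanish. To leading order $R=-iu_1$, $Y=-iu_2$, $\beta=\beta_2$ and $\bar RY-R\bar Y=-i\dd|u_1|^2$. This gives all terms of $\C_0$ and $\C_{-1}$ except the last. The last terms come from the passage from $Q'$ to $\tilde Q$, which does not affect degree four.

By \eqref{Ha}, the right side of \eqref{yeq} is built from $\hat W_y,\hat Q_y$ and their conjugates by products and the $C_k$. The relation $\bar P_\alpha[\hat U_y/(1-\hat\chi_y)]=0$ expresses $\bar P\hat U_y$ through terms of the same kind, of degree at least two. By iteration, $\hat U_y$ is built in this way from $P\hat U_y$. This proves the last statement.
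\end{proof}

\begin{lemma}\label{struct}
For $j\ge-1$, the expressions $\bar P\C_j$ and $F_j^{(3)}-\frac i2|u_2|^2u_{j+1}$ are null. They are $O(\B_0\|u\|_\infty)$ in $L^2$ and $O(\B_0\|u\|_4)$ in $L^{4/3}$. For $j,l\ge0$, the expression $\V_3(u_j\bar u_l)$ is null and is $O(\B_0\|u\|_4^2)$ in $L^1$.
\end{lemma}

\begin{proof}
Let $\mathsf n$ stand for any $\dd(u_j\bar u_l)$, and $u$ for any $u_j$. Note that $\pa(u_j\bar u_l)=-\dd(u_{j+1}\bar u_l+u_j\bar u_{l+1})$. Two monomials $u\bar uu$ with the same sum of indices differ by terms $\mathsf nu$. So, by Lemma \ref{cubic} and modulo terms $\mathsf nu$ and $uH\mathsf n$,
\[
\C_j\equiv\tfrac i2|u_2|^2u_{j+1}\equiv-\tfrac12\pa(|u_1|^2u_{j+1}).
\]
For holomorphic $f$ we have
\[
\pa\bar P[qf]=\tfrac i2\pa[H,q]f=\tfrac i2\big(C_1(q_\alpha;f)-q_\alpha Hf\big).
\]
Apply this with $q=|u_1|^2$. Both expressions in the statement are then sums of terms $\mathsf nu$, $uH\mathsf n$, $H(\mathsf nu)$, $H(uH\mathsf n)$ and $C_1(\mathsf n;u)$, and the bounds follow from the Appendix. Finally, the terms $\frac i2|u_2|^2u_{j+1}$ contribute $\frac12|u_2|^2\dd(u_j\bar u_l)$ to $\V_3(u_j\bar u_l)$.
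\end{proof}

\section{Space-Time Estimates}

\begin{proposition}\label{str}
On every subinterval $I$ of length at most $\delta^{-4}$ we have $\int_I\|u\|_\infty^4\lesssim\delta^4$. Consequently
\[
\int_0^{T_0}\|u\|_\infty^4\lesssim\delta^8T_*,\qquad\int_0^{T_0}\|u\|_p^p\lesssim\delta^{2p-2}T_*\quad(2\le p\le6).
\]
\end{proposition}

\begin{proof}
We have $(\partial_t\mp i|D|^{1/2})v_\pm=\frac12(F_0\pm|D|^{1/2}F_{-1})$. The $t^{-1/2}$ dispersive bound, the $TT^*$ argument and scaling give $\|e^{\pm it|D|^{1/2}}f\|_{L^4L^\infty}\lesssim\|f\|_{H^1}$; see \cite[\S4.1]{Zh}.

Fix $n'=n+c$ and let $X=\sum_\pm\|v_\pm\|_{L^4(I;W^{n',\infty})}$. In $H^{n'+1}$ the right side of the equation is bounded by $\sum_\pm\|v_\pm\|_{W^{n'+c,6}}^3+\delta^{30}$. By the Gagliardo--Nirenberg inequality,
\[
\|v_\pm\|_{W^{n'+c,6}}^3\lesssim\|v_\pm\|_{W^{n',\infty}}^2\|v_\pm\|_{H^{n'+3c}} .
\]
Thus $X\lesssim\delta+\delta|I|^{1/2}X^2$. By continuity, $X\lesssim\delta$ if $|I|$ is at most a small multiple of $\delta^{-4}$. Now add over subintervals and use $\|u\|_p^p\lesssim\delta^2\|u\|_\infty^{p-2}$.
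\end{proof}

Let $\mu_j=|u_j|^2$, $\rho_j=2\Re(\bar u_ju_{j+1})$ and $e_j=|u_{j+1}|^2+\Re(\bar u_ju_{j+2})$. From \eqref{jets},
\begin{equation}\label{laws}
\dd\rho_j+\pa\mu_j=0,\qquad\dd e_j+\tfrac12\pa\rho_j=0 .
\end{equation}

\begin{proposition}\label{mor}
We have $\sup_h\int_0^{T_0}\B_h^2\lesssim\delta^{10-\theta}T_*$.
\end{proposition}

\begin{proof}
Expanding both sides verifies the identity
\[
\mu_je_l^h+e_j\mu_l^h-\rho_j\rho_l^h=2|\dd(u_j\bar u_l^h)|^2-\tfrac12\dd^2(\mu_j\mu_l^h).
\]
By \eqref{laws}, the functional
\[
I=\iint_{\alpha<\alpha'}\big(\rho_j(\alpha)e_l^h(\alpha')-e_j(\alpha)\rho_l^h(\alpha')\big)-\frac12\int\dd(\mu_j\mu_l^h)
\]
therefore satisfies $\dd I=-2\|\dd(u_j\bar u_l^h)\|_{L^2}^2$. Also $|I|\lesssim\delta^4$. By Lemma \ref{struct}, $(\partial_t-\dd)(u_j\bar u_l)$ is $O(\B_0\|u\|_4^2+\|u\|_5^5+\delta^{30})$ in $L^1$. Hence
\[
|(\partial_t-\dd)I|\lesssim\delta^2\B_0\|u\|_4^2+\delta^2\|u\|_5^5+\|u\|_6^6+\delta^{30},
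\]
where the right side is taken at level $n+c$.

Let $x_n$ be $(\delta^{10}T_*)^{-1}\sup_h\int\B_h^2$ at level $n$. Integrating in time and using Proposition \ref{str} gives $x_n\lesssim1+x_{n+c}^{1/2}$. The bound $\B_h\lesssim\|u\|_4^2$ gives $x_n\lesssim\delta^{-4}$ at every level. After $k$ iterations, with $4\cdot2^{-k}\le\theta$, the claim follows.
\end{proof}

\section{Construction of the Energies}

\subsection{Two Algebraic Lemmas}

Take the signs $(+,-,+,-)$. Let $\M_0(f_1,\dots,f_4)=f_1f_2f_3f_4$ and $\M_1(f_1,\dots,f_4)=iH(f_1f_2)f_3f_4$.

\begin{lemma}\label{quartic}
For $j\ge-1$ and $l\ge0$ there are polynomials $\p_1,\dots,\p_6$ such that
\begin{align}
\Re(\C_j\bar u_l)&=\dd\big(\M_0[\p_1]+\M_1[\p_2]\big)+\pa\M_0[\p_3]+\M_1[(\tau_1-\tau_2)(\tau_3-\tau_4)\p_4],\label{qloc}\\
\int\Re(\C_j\bar u_l)&=\dd\int\big(\M_0[\p_5]+\M_1[\p_6]\big).\label{qint}
\end{align}
\end{lemma}

\begin{proof}
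By Lemma \ref{cubic}, $\C_j\bar u_l=i\M_0[\p]+i\M_1[(\tau_1-\tau_2)\p']$ with real polynomials $\p,\p'$. Let $\p^*(\tau)=\p(\tau_2,\tau_1,\tau_4,\tau_3)$. For real $\p$ we have $\overline{\M_0[\p]}=\M_0[\p^*]$ and $\overline{\M_1[\p]}=-\M_1[\p^*]$. So the real part has the same form, now with $\p^*=-\p$ and $\p'^*=-\p'$. We may also take $\p$ symmetric in $\tau_1,\tau_3$ and in $\tau_2,\tau_4$.

Then $\p$ vanishes on both planes
\[
\Pi_1=\{\tau_1=\tau_2,\ \tau_3=\tau_4\},\qquad\Pi_2=\{\tau_1=\tau_4,\ \tau_2=\tau_3\}.
\]
Modulo $\Omega$, any such polynomial is divisible by $(\tau_1-\tau_2)(\tau_1-\tau_4)\equiv\Xi/2$. So it lies in the ideal $(\Omega,\Xi)$. The polynomial $\p'$ vanishes on $\Pi_1$, so it lies in $(\Omega,\tau_3-\tau_4)$. Now \eqref{symb} gives \eqref{qloc}.

Let $\mathsf s=(\tau_1-\tau_2)\p'$, so that $\mathsf s^*=\mathsf s$. Since $H$ is antisymmetric, in $\int\M_1[\mathsf s]$ we may replace $\mathsf s$ by $\frac12\big(\mathsf s(\tau)-\mathsf s(\tau_3,\tau_4,\tau_1,\tau_2)\big)$. This polynomial vanishes on both planes, and \eqref{qint} follows.
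\end{proof}

\begin{lemma}\label{quintic}
Let $m=5$, with any signs. Let $\mathcal J$ be the ideal generated by $\Omega$, $\Xi$ and the products $(\tau_i-\tau_j)(\tau_k-\tau_l)$ with $i,j,k,l$ distinct. There is an absolute $d_0\ge1$ such that every monomial of degree at least $d_0$ divisible by $\tau_1\cdots\tau_5$ lies in $\mathcal J$.
\end{lemma}

\begin{proof}
Changing all the signs, we may assume that at least three are positive.

Suppose at least four are positive. At a complex zero of $\mathcal J$, four coordinates have a common value $\tau$; call the fifth $x$. The equations $\Omega=\Xi=0$ read $k\tau\pm x=k\tau^2\pm x^2=0$, with $(k,\pm)$ equal to $(4,+)$, $(4,-)$ or $(2,+)$. They force $\tau=x=0$, and the claim follows from the Nullstellensatz.

For the signs $(+,+,+,-,-)$ we have $\tau_1=\Omega-(\tau_2-\tau_4)-(\tau_3-\tau_5)$. Modulo $\Omega$, $\tau_1-\tau_5$ and $\tau_3-\tau_5$ we have $\Xi\equiv-2\tau_2\tau_3$. Hence $(\tau_2-\tau_4)\tau_2\tau_3\in\mathcal J$. By symmetry $(\tau_3-\tau_5)\tau_2\tau_3\in\mathcal J$. So $\tau_1\tau_2\tau_3\in\mathcal J$.
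\end{proof}

\subsection{The Energy Inequality}

\begin{proposition}\label{energy}
We have $\E=\langle\tU,\tU\rangle+O(\|u\|_4^4+\delta^{30})$. For $d_0\le d\le4n$ there is a functional $E_d=\langle\Theta^d\tU,\tU\rangle+O(\|u\|_4^4)$ such that
\begin{equation}\label{flux}
|E_d(t)-E_d(0)|\lesssim\delta^{20}t+\delta^{-\theta}\sup_h\int_0^t\|u\|_\infty\big(\B_h^2+\|u\|_6^6\big)\lesssim\delta^{11-2\theta}T_* .
\end{equation}
\end{proposition}

\begin{proof}
For $d\ge0$, the part of degree $m$ of $\partial_t\langle\Theta^d\tU,\tU\rangle$ is the form
\[
\Lambda_d^{(m)}=2\Re\int F_0^{(m-1)}\bar u_d+F_{-1}^{(m-1)}\bar u_{d+1},\qquad m\ge4 .
\]

\emph{Degree four.} The projection $P$ can be dropped under the integral. By \eqref{qint}, $\Lambda_d^{(4)}=-\dd A_d^{(4)}$, where $A_d^{(4)}$ is a combination of forms $\int qq'$ and $\int(Hq)q'$, with $q,q'$ of the type $u_j\bar u_l$. By Lemma \ref{struct}, $\V_3A_d^{(4)}$ is null.

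\emph{Degree five.} For $d\ge d_0$, Lemmas \ref{cubic} and \ref{quintic} and \eqref{symb} give a form $A_d^{(5)}$ such that $\Lambda_d^{(5)}+\dd A_d^{(5)}$ is doubly null.

\emph{Degree six.} Expand $\E$ in $\tU$ as $\langle\tU,\tU\rangle+\E^{(3)}+\E^{(4)}+\cdots$. Conservation of $\E$, applied to data $\lambda U$ and expanded in $\lambda$, gives an identity in each degree. Degrees three and four give
\[
\dd\E^{(3)}=0,\qquad\dd\big(\E^{(4)}-A_0^{(4)}\big)=0 .
\]
A form of degree $m\ge3$ that is invariant under the linear flow vanishes, because $\|u\|_m\to0$ along that flow for a dense set of data. So $\E^{(3)}=0$, which proves the first claim, and $\E^{(4)}=A_0^{(4)}$. Degree six now reads
\begin{equation}\label{six}
\Lambda_0^{(6)}=-\dd\E^{(6)}-\V_3A_0^{(4)} .
\end{equation}

Let $X$ be differentiation along the vector field $\tU\mapsto\Theta^d\tU$. It multiplies the polynomials of a form by $\sum_i\tau_i^d$. So it commutes with $\dd$ and preserves null forms. The form $\Lambda_d^{(6)}$ is obtained from $\Lambda_0^{(6)}$ by multiplying by $\tau_6^d$, and $\tau_6^d-\frac16\sum_i\tau_i^d$ lies in the ideal generated by the differences $\tau_6-\tau_i$. Hence $\Lambda_d^{(6)}-\frac16X\Lambda_0^{(6)}$ is null. Applying $X$ to \eqref{six}, we see that $\Lambda_d^{(6)}+\frac16\dd X\E^{(6)}$ is null.

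\emph{Conclusion.} Set
\[
E_d=\langle\Theta^d\tU,\tU\rangle+A_d^{(4)}+A_d^{(5)}+\tfrac16X\E^{(6)} .
\]
Up to $O(\delta^{30})$, its time derivative is the sum of a doubly null quintic form, a null sextic form, and forms of degree at least seven.

All the polynomials have degree at most $d+c$. Modulo $\Xi$, a monomial of degree $D$ is a combination of monomials of degree at most $D/2+1$ in each variable: if the degree in $\tau_i$ is larger, eliminate $\tau_i^2$, and repeat. Applying this to the cofactors of the null factors, and to the remaining forms, we make all indices at most $2n+c$. Now \eqref{null} and $\|u\|_8^4\lesssim\|u\|_\infty\|u\|_6^3$ give the first inequality in \eqref{flux}. The second follows from $\|u\|_\infty\lesssim\delta$ and Propositions \ref{str} and \ref{mor}.
\end{proof}

\subsection{The Local Conservation Laws}

\begin{proposition}\label{local}
For $0\le j\le n$ there are elementary expressions $g_j,f_j$, sums of products of degrees four and five with indices at most $2j+c$, with the following property. Let
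\[
S_j=\partial_t(\rho_j+g_j)+\pa(\mu_j+f_j).
\]
If $|\kk|\le1$, $\|\kk\|_{L^1}\ge1$ and $\kk_1(\alpha)=\int_{-\infty}^\alpha\kk$, then
\[
\int_0^{T_0}\|\kk_1*S_j\|_{W^{1,\infty}}\lesssim\|\kk\|_{L^1}\delta^{9-2\theta}T_* .
\]
\end{proposition}

\begin{proof}
By \eqref{laws}, $\partial_t\rho_j+\pa\mu_j=2\Re(F_j\bar u_{j+1}+F_{j+1}\bar u_j)$.

In degree four, write $F^{(3)}=\C-\bar P\C$ and apply \eqref{qloc}. The first two terms of \eqref{qloc} are absorbed in $g_j$ and $f_j$. The last is $O(\B_0^2)$ in $L^1$.

In degree five, use the elementary representation of $F^{(4)}$. The polynomials have no constant term, and $\sum\varepsilon_i\ne0$. So they lie in the ideal generated by $\Omega$ and the differences $\tau_i-\tau_j$. After a further correction of $g_j$, the quintic terms are null.

Thus $S_j=S'+S''$, where $\int\|S'\|_{L^1}\lesssim\delta^{10-2\theta}T_*$ by \eqref{null} and Propositions \ref{str} and \ref{mor}, and
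\[
S''=-2\Re\big(\bar u_{j+1}\bar P\C_j+\bar u_j\bar P\C_{j+1}\big).
\]
By Lemma \ref{struct}, $\|S''\|_{L^2}\lesssim\B_0\|u\|_\infty^2$, which controls $\kk*S''$.

For $\kk_1*S''$, let $\eta=\kk_1(\alpha_0-\cdot)$. We have
\[
\int\eta\,\bar u_l\,\bar P\C=\int P[\eta\bar u_l]\,\bar P\C .
\]
The dyadic piece $u_{l,\lambda}$ interacts only with frequencies $\gtrsim\lambda$ of $\eta$, and that part of $\eta$ is $O(\lambda^{-1/2}\|\kk\|_{L^1})$ in $L^2$. For $l\ge1$, therefore,
\[
\|P[\eta\bar u_l]\|_{L^2}\lesssim\|\kk\|_{L^1}\sum_\lambda\lambda^{-1/2}\|u_{l,\lambda}\|_{L^\infty}\lesssim\|\kk\|_{L^1}\big(\delta^{-\theta}\|u\|_\infty+\delta^6\big).
\]
Here we used Bernstein's inequality for $\lambda\le\delta^{10}$. The only term with $l=0$ contains $\C_1=i\pa\C_{-1}$. Integrating by parts reduces it to $l=2$ and to the term $\int\eta'\bar u_0\bar P\C_{-1}$, which is bounded like $\kk*S''$.

Finally, $\int\B_0\|u\|_\infty^2\lesssim\delta^{9-\theta}T_*$ and $\delta^6\int\B_0\|u\|_\infty\lesssim\delta^{12}T_*$.
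\end{proof}

\section{Estimates of the Highest Derivatives}

Let $0<\kappa<1$. Choose $\theta$ small in terms of $\kappa$, and then a large integer $N$. Put
\[
\sigma=200N,\qquad\ell=\sigma+N,\qquad s=\ell+1,\qquad J=5N .
\]

\begin{proposition}\label{top}
Let $U$ be a smooth solution on $[0,T_0]$, where $T_0\le\delta^{-9+\kappa/2}$. If $\|U(0)\|_{\HH^s}\le\delta$ and $\|U(t)\|_{\HH^\sigma}\le\delta$ on $[0,T_0]$, then $\|U(t)\|_{\HH^{s-2}}\lesssim\delta^{-10}$ there.
\end{proposition}

Let $T_f$ be Bony's paraproduct, with the convention $T_{1+f}=I+T_f$. It commutes with $P$, and is bounded on every $H^\mu$ by $C\|f\|_{L^\infty}$. We use the following standard facts \cite{Bo}, for $\varrho>0$ and $f,g\in H^{\varrho+1}$. The operator $T_fT_g-T_{fg}$ maps each $H^\mu$ to $H^{\mu+\varrho}$, and $fg-T_fg-T_gf\in H^{2\varrho}$. Moreover,
\begin{equation}\label{para}
\|fg-T_fg\|_{H^2}\lesssim\|f\|_{H^{\varrho+3}}\|g\|_{H^{-\varrho}} .
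\end{equation}

\begin{proof}
\textbf{Step 1. The good unknowns.} Write $f\equiv g$ if $f-g=O(1)$ in $H^{2\sigma-c}$. Let $Q^\sharp$ be $Q$ with its low frequencies smoothly removed. As in \cite{AM,HIT}, we subtract $T_RW$ from it. Set
\[
r=Q^\sharp-T_RW,\qquad\nu=T_{(1+a)(1-Y)}W,\qquad\fa=\frac{1+a}{|1+\W|^2},\qquad\gamma=\frac{D_ta}{1+a}-M,
\]
and $\D=\partial_t+T_b\pa$, $\mathcal A=T_\fa\pa$. The function $\gamma$ has degree at least two. By \eqref{hit}, $D_t\fa=(\gamma+b_\alpha)\fa$.

Applying $P$ to \eqref{ww} and expanding the products gives
\[
\D W+T_{1+\W}Pb\equiv0,\qquad\D Q^\sharp+T_{Q_\alpha}Pb\equiv iW .
\]
We have $Pb=P[R(1-\bar Y)]\equiv T_{1-\bar Y}R$. The relation $Q_\alpha=(1+\W)R$ gives $T_{1+\W}R\equiv r_\alpha+T_{R_\alpha}W$. Hence
\[
\D W\equiv-T_{1-\bar Y}(r_\alpha+T_{R_\alpha}W),\qquad\D Q^\sharp-T_R\D W\equiv iW .
\]
Using $\D T_fW\equiv T_{D_tf}W+T_f\D W$ and \eqref{hit}, we obtain
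\begin{equation}\label{good}
\D\nu+\mathcal Ar\equiv T_\gamma\nu,\qquad\D r\equiv i\nu .
\end{equation}

\textbf{Step 2. Differentiating the system.} Let $\nu_j=\mathcal A^j\nu$, $r_j=\mathcal A^jr$ and $\gamma_j=(\fa\pa)^j\gamma$. The functions $\nu_j,r_j$ are holomorphic and are $O(1)$ in $H^{\sigma-j-1}$. Since $\fa-1$ is small,
\begin{equation}\label{equiv}
\|U\|_{\HH^{\ell-1}}\lesssim\|\nu_\ell\|_{L^2}+\|r_\ell\|_{L^2}+1,\qquad
\|\nu_\ell\|_{L^2}+\|r_\ell\|_{H^{1/2}}\lesssim\|U\|_{\HH^{s}} .
\end{equation}

Modulo operators of order $c+j-\sigma$, we have $[\D,\mathcal A]=T_\gamma\mathcal A$ and $[\mathcal A,T_{\gamma_j}]=T_{\gamma_{j+1}}$. Apply $\mathcal A^\ell$ to \eqref{good}, and commute $T_\gamma$ to the left at most $2N$ times. The errors are bounded in $H^{2\sigma-\ell-c}$, and the terms containing $\gamma_{2N}$ are bounded in $H^{N-1}$. By \eqref{para} we may then replace paraproducts by products. This gives, with constants $\lambda_j,\lambda_j'$,
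\begin{equation}\label{high}
\begin{aligned}
D_t\nu_\ell+\fa\pa r_\ell&=G_1:=(\ell+1)\gamma\nu_\ell+\sum_{j=1}^{2N}\lambda_j\gamma_j\nu_{\ell-j}+O_{H^2}(1),\\
D_tr_\ell-i\nu_\ell&=G_2:=\ell\gamma r_\ell+\sum_{j=1}^{2N}\lambda_j'\gamma_jr_{\ell-j}+O_{H^2}(1).
\end{aligned}
\end{equation}
Let $e=\fa^{-1}|\nu_\ell|^2+\Im(r_\ell\pa\bar r_\ell)$. A direct computation gives
\begin{equation}\label{eloc}
(D_t+b_\alpha)e=\fa^{-1}\big(2\Re(\bar\nu_\ell G_1)-\gamma|\nu_\ell|^2\big)+2\Im(G_2\pa\bar r_\ell)+\pa\Im\big(r_\ell\overline{(i\nu_\ell+G_2)}\big).
\end{equation}

\textbf{Step 3. The weight.} Define
\[
\kk(\alpha)=\langle\alpha\rangle^{-1+1/N}\langle\delta^{10}\alpha\rangle^{-1},\qquad\Phi=\delta^{10}+\kk*\sum_{j\le J}\mu_j .
\]
Then $\|\kk\|_{L^1}\lesssim\delta^{-10/N}$, $|\pa^i\kk|\lesssim\kk$ and $\kk*\kk\lesssim\|\kk\|_{L^1}\kk$. Hence $|\pa^i\Phi|\lesssim\Phi\lesssim\delta^2$.

Let $\lambda=\delta^{-1/(20N)}$. We claim that
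\begin{equation}\label{bern}
\kk*\mu_j\lesssim\lambda^{j-J+1}\Phi,\qquad J<j\le3J .
\end{equation}
Indeed, $u_j=(i\pa)^iu_{j-2i}$ with $j-2i\in\{J-1,J\}$. The part of $u_j$ at frequencies below $\lambda$ is $\lambda^i$ times a rapidly decaying average of $u_{j-2i}$. The rest is $O(\lambda^{-100N}\delta)=O(\delta^6)$ in $L^\infty$. This proves \eqref{bern}.

Next let $Z$ be an elementary expression of degree $m\ge2$, with indices at most $j_0\le3J$. Let $\omega=\langle\cdot-\alpha_0\rangle^{-1+1/N}$ and $\Psi=\int\omega\sum_{j\le j_0+c}\mu_j$. The weight $\omega$ is in $A_2$, so $H$ is bounded on $L^2(\omega)$. By induction, a subexpression of degree $m'$ is $O(\delta^{m'-1}\Psi^{1/2})$ in $H^2(\omega)$. Each term of $Z$ has the form $fg$ or $H(fg)$, and both are bounded at $\alpha_0$ by $\|f\|_{H^2(\omega)}\|g\|_{H^2(\omega)}$. Since $\omega\lesssim\kk(\cdot-\alpha_0)+\delta^9$, we conclude that
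\[
|Z|\lesssim\delta^{m-2}\Big(\delta^{11}+\kk*\sum_{j\le j_0+c}\mu_j\Big).
\]
With \eqref{bern}, and with $g_j,f_j$ as in Proposition \ref{local}, this yields
\begin{equation}\label{dom}
|\pa^i\gamma|\lesssim\Phi\quad(i\le2N+1),\qquad\kk*(|g_j|+|f_j|)\lesssim\delta\Phi\quad(j\le J).
\end{equation}

Now put
\[
\varphi=\kk_1*\sum_{j\le J}(\rho_j+g_j),\qquad w=e^{K\varphi},
\]
where $K$ is a large constant. We have $|\varphi|\lesssim\delta^{2-10/N}$. By \eqref{bern} and \eqref{dom}, $|\pa^i\varphi|\lesssim\lambda^2\Phi$ for $i\ge1$. Thus $w\approx1$, and its derivatives are small. Moreover,
\[
D_t\varphi=-\Phi'+S,\qquad\Phi'=\Phi+\kk*\sum f_j-b\varphi_\alpha,\qquad S=\delta^{10}+\kk_1*\sum S_j .
\]
Here $\Phi'\approx\Phi$ and $|\pa^i\Phi'|\lesssim\Phi$ for $i\le2N$. By Proposition \ref{local},
\begin{equation}\label{Sint}
\int_0^{T_0}\|S\|_{W^{1,\infty}}\lesssim\delta^{\kappa/2-2\theta-10/N}\le1 .
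\end{equation}

\textbf{Step 4. Two weighted inequalities.} Let $\psi=\Phi^{1/2}$, and let $\|\cdot\|$ be the $L^2$ norm. For a large constant $L$,
\[
\|\psi f\|\le L^{-1}\|\pa(\psi f)\|+C_L\|\psi f\|_{H^{-2N}} .
\]
Since $|\pa^i\psi|\lesssim\psi\lesssim1$, it follows that $\|\psi f\|\lesssim\|\psi f_\alpha\|+\|f\|_{H^{-2N}}$. By \eqref{para}, $\fa\pa r_{\ell-j}=r_{\ell-j+1}+O_{H^2}(1)$, and similarly for $\nu$. So for $1\le j\le2N$,
\begin{equation}\label{lower}
\|\psi\nu_{\ell-j}\|\lesssim\|\psi\nu_\ell\|+1,\qquad\|\psi r_{\ell-j}\|+\|\psi\pa r_{\ell-j}\|\lesssim\|\psi r_\ell\|+1 .
\end{equation}

Next let $\phi>0$, with $\phi^{1/2}$ bounded in $W^{2N,\infty}$, and put $z=\phi^{1/2}r_\ell$. Then $\int\phi\,\Im(r_\ell\pa\bar r_\ell)=\int(-\xi)|\hat z|^2$. We have $\|z\|_{H^{-N-1}}\lesssim1$. Since $r_\ell$ is holomorphic, we also have $\|\bar Pz\|_{H^{1/2}}\lesssim1$. Splitting the integral at $\xi=\pm L$ gives, for all $L\ge1$,
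\begin{equation}\label{gard}
\int\phi\,\Im(r_\ell\pa\bar r_\ell)\ge\tfrac12\||D|^{1/2}z\|^2+\tfrac L2\|z\|^2-CL^{2N+3}.
\end{equation}
In particular, for a suitable constant $C$,
\[
\mathcal F:=\int we+C\approx\|\nu_\ell\|^2+\|r_\ell\|_{H^{1/2}}^2+1 .
\]

\textbf{Step 5. The energy inequality.} By \eqref{high} and \eqref{eloc},
\[
\frac{d\mathcal F}{dt}=-\int w\big(K\Phi'-(2\ell+1)\gamma\big)\frac{|\nu_\ell|^2}\fa-\int w(K\Phi'-2\ell\gamma)\Im(r_\ell\pa\bar r_\ell)+K\int wSe+\mathcal R .
\]
Here $\mathcal R$ collects the terms with $\gamma_j$, $j\ge1$, the terms $O_{H^2}(1)$, and the term with $w_\alpha$. In the terms containing $\pa\bar r_\ell$ we integrate by parts once. Let $A=\|\psi\nu_\ell\|+\|\psi r_\ell\|+1$. Then \eqref{dom} and \eqref{lower} give
\[
|\mathcal R|\le C_1A^2+C_K\lambda^2\|\psi r_\ell\|A+C_K\mathcal F^{1/2},
\]
with $C_1$ independent of $K$. Also $|\int wSe|\lesssim\|S\|_{W^{1,\infty}}\mathcal F$.

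Fix $K$ large. By \eqref{dom}, the coefficients in the first two integrals are comparable to $K\Phi$. The first integral absorbs the multiples of $\|\psi\nu_\ell\|^2$. To the second we apply \eqref{gard}, with $L$ a large multiple of $\lambda^4$. It then absorbs the multiples of $\lambda^4\|\psi r_\ell\|^2$, at the cost $CL^{2N+3}\lesssim\delta^{-1}$. Therefore
\[
\frac{d\mathcal F}{dt}\lesssim\|S\|_{W^{1,\infty}}\mathcal F+\mathcal F^{1/2}+\delta^{-1}.
\]
By \eqref{Sint} and Gronwall's inequality, $\mathcal F\lesssim1+T_0^2+\delta^{-1}T_0\lesssim\delta^{-20}$. Now \eqref{equiv} finishes the proof.
\end{proof}

\section{Long Time Existence of Small Solutions}

\begin{theorem}\label{life}
Let $0<\kappa<1$, let $N\ge N_0(\kappa)$, and put $\sigma=200N$, $s=201N+1$. There are $C_0,\delta_0>0$ such that the following holds. If $\|U_0\|_{\HH^s}\le\delta\le\delta_0$, then the solution of \eqref{ww} with data $U_0$ exists for $0\le t\le\delta^{-9+\kappa}$, and satisfies $\|U(t)\|_{\HH^\sigma}\le C_0\delta$ there.
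\end{theorem}

\begin{proof}
Suppose that $\|U\|_{\HH^\sigma}\le C_0\delta$ on $[0,T_0]$, with $T_0\le T_*=\delta^{-9+\kappa}$. Proposition \ref{top}, with $C_0\delta$ in place of $\delta$, gives $\|U\|_{\HH^{\sigma+N-1}}\lesssim\delta^{-10}$. By interpolation,
\[
\|U\|_{\HH^{\sigma+c}}\lesssim\delta^{1-11c/(N-1)} .
\]
For large $N$ and small $\delta$, the a priori assumption thus holds at level $n=\sigma$, with $\delta_1=\delta^{1-\theta}$ in place of $\delta$.

By Proposition \ref{energy},
\[
\E+E_{4\sigma}=\|U\|_{\HH^0}^2+\||D|^\sigma U\|_{\HH^0}^2+O(\delta_1^3).
\]
On $[0,T_0]$ this quantity changes by $O(\delta_1^{11-2\theta}T_*)$. Both errors are $o(\delta^2)$ when $13\theta<\kappa$. Hence $\|U\|_{\HH^\sigma}\le C\delta$, with $C$ independent of $C_0$, once $\delta$ is small. Take $C_0=2C$. Local well-posedness and continuity then allow us to take $T_0=T_*$.
\end{proof}

\section{Justification of the Modulation Approximation}

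Define the envelope $B^\epsilon$ of a solution by
\[
W(\alpha,t)=\epsilon B^\epsilon\big(\epsilon(\alpha-t/2),\epsilon^2t\big)e^{i(t-\alpha)} .
\]
The quantity $(\Theta-1)U=(iQ_\alpha-W,W-Q)$ measures the distance from the form \eqref{packet}. It is small when $Q\approx W$ and the spectrum of $W$ is concentrated near $-1$.

For $B\in L^2$ and $\Im\lambda>0$, put $q=\sqrt2B$ and consider the Zakharov--Shabat system \cite{ZS}
\[
\phi_1'=-i\lambda\phi_1+q\phi_2,\qquad\phi_2'=i\lambda\phi_2-\bar q\phi_1 .
\]
Let $\phi\sim(1,0)e^{-i\lambda X}$ at $-\infty$ and $\psi\sim(0,1)e^{i\lambda X}$ at $+\infty$ be its Jost solutions. The function $\mathsf a(\lambda;B)=\phi_1\psi_2-\phi_2\psi_1$ is conserved by \eqref{nls}. Its zeros give the amplitudes and velocities of the solitons contained in $B$.

\begin{theorem}\label{mod}
Let $0<\kappa<1$ and $M_0,\mathscr T>0$, and let $s$ be as in Theorem \ref{life}, with $N$ large in terms of $\kappa$. For small $\epsilon$, consider data with $\|U_0^\epsilon\|_{\HH^s}\le M_0\epsilon^{1/2}$. The solutions $U^\epsilon$ exist for $0\le t\le\epsilon^{-9/2+\kappa}$, and the following hold.
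\begin{enumerate}
\item Suppose that $B^\epsilon(0)\to B_0$ in $L^2$ and $\|(\Theta-1)U_0^\epsilon\|_{\HH^0}=o(\epsilon^{1/2})$. Then $\|(\Theta-1)U^\epsilon\|_{\HH^0}=o(\epsilon^{1/2})$ uniformly on the whole time interval. Moreover $B^\epsilon\to B$ in $C([0,\mathscr T];L^2)$, where $B$ solves \eqref{nls} with data $B_0$.
\item Suppose that $\|(\Theta-1)U_0^\epsilon\|_{\HH^{s-1}}\le M_0\epsilon^{3/2}$. Then, for $0\le T=\epsilon^2t\le\epsilon^{-1+\kappa}$,
\begin{gather}
\|(\Theta-1)U^\epsilon(t)\|_{\HH^1}\lesssim\epsilon^{3/2},\qquad\|B^\epsilon(T)\|_{H^1}\lesssim1,\label{m1}\\
|\mathsf a(\lambda;B^\epsilon(T))-\mathsf a(\lambda;B^\epsilon(0))|\lesssim\epsilon(1+T),\label{m2}
\end{gather}
locally uniformly in $\Im\lambda>0$. If $[T_1,T_1+\mathscr T]\subset[0,\epsilon^{-1+\kappa}]$, $0<r\le3$, and $B$ solves \eqref{nls} with $\|B(T_1)\|_{H^r}\lesssim1$, then
\begin{equation}\label{m3}
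\sup_{T_1\le T\le T_1+\mathscr T}\|B^\epsilon(T)-B(T)\|_{L^2}\lesssim\|B^\epsilon(T_1)-B(T_1)\|_{L^2}+\epsilon^{r/3}.
\end{equation}
\end{enumerate}
The constants do not depend on $\epsilon$ or $T_1$.
\end{theorem}

For example, restrict the spectrum of $\epsilon B_0(\epsilon\alpha)e^{-i\alpha}$ to $|\xi+1|\le\frac12$, and use the result for both $W$ and $Q$. Part (1) applies if $B_0\in L^2$, and to all perturbations that are $o(\epsilon^{1/2})$ in $\HH^s$. Part (2) applies if $B_0\in H^1$, and to all perturbations that are $O(\epsilon^{3/2})$. By \eqref{m1}, we may then take $B(T_1)=B^\epsilon(T_1)$ and $r=1$ in \eqref{m3}. For $r=3$, \eqref{m3} gives the $L^2$ error $O(\epsilon^{3/2})$ in $W$ obtained in \cite{TW,IT1}.

\begin{proof}
Existence follows from Theorem \ref{life}, and the a priori assumption holds with $\delta\approx\epsilon^{1/2}$ at each fixed level.

\textbf{Step 1. Concentration of the spectrum.} Fix a large odd $d\ge d_0$, independent of $N$, and work at level $n=d$. Put
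\[
\Gamma=\|(1-\Theta^d)\tU\|_{\HH^0}\approx\|(\Theta-1)\tU\|_{\HH^{(d-1)/2}},\qquad\Gamma_+=\|(\Theta-1)\tU\|_{\HH^{d+c}} .
\]
Since $\Theta=\pm|D|^{1/2}$ on $v_\pm$, these norms control $(\pa+i)v_+$, $v_-$ and $u_{j+1}-u_j$. Interpolation with $\HH^{\sigma-c}$ gives $\Gamma_+\lesssim\Gamma^{1-\theta}\delta^\theta$ for large $N$.

Apply the Gagliardo--Nirenberg inequality to $e^{i\alpha}v_+$, and use $\pa^kv_+=(-i)^kv_++O_{H^1}(\Gamma_+)$. We obtain
\begin{equation}\label{gn}
\|u\|_p\lesssim\delta^{\frac12+\frac1p}\Gamma^{\frac12-\frac1p}\quad(2\le p\le\infty),\qquad\B_h\lesssim\|u\|_\infty\Gamma_+ .
\end{equation}
The difference $U-\tU$ is at least quadratic, so $\|U-\tU\|_{\HH^d}\lesssim\delta^{3/2}\Gamma^{1/2}+\delta^{30}$. The same argument applies with $U$ and $\tU$ exchanged. So $\Gamma+\delta^3$ is comparable to the corresponding quantity for $U$.

Let $E=\E-2E_d+E_{2d}$. By Proposition \ref{energy} and \eqref{gn}, $E=\Gamma^2+O(\delta^3\Gamma+\delta^{30})$. Hence
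\[
\Gamma(t)^2\lesssim\Gamma(0)^2+\delta^6+|E(t)-E(0)| .
\]
In case (1), $\Gamma(0)=o(\delta)$ by interpolation. The second bound in \eqref{flux} then gives $\Gamma=o(\delta)$ for $t\le\epsilon^{-9/2+\kappa}$.

In case (2), $\Gamma(0)\lesssim\delta^3$. As long as $\Gamma\le C_1\delta^3$, the first bound in \eqref{flux} and \eqref{gn} give $|E(t)-E(0)|\lesssim\delta^{12-5\theta}t$. This is $o(\delta^6)$ for $t\le\epsilon^{-3+\kappa}$. By continuity $\Gamma\lesssim\delta^3$ on this interval, which proves \eqref{m1}.

\textbf{Step 2. Comparison with NLS.} We claim that $v=v_+$ satisfies
\begin{equation}\label{veq}
v_t=i|D|^{1/2}v+\tfrac i2|v|^2v+f,\qquad\|f\|_{L^2}\lesssim\|u\|_\infty^2\Gamma+\delta\|u\|_\infty^3+\delta^{30}.
\end{equation}
The nonlinearity is $\frac12(F_0+|D|^{1/2}F_{-1})$. By Lemma \ref{struct}, its cubic part is
\[
\tfrac i4\big(|u_2|^2u_1+|D|^{1/2}(|u_2|^2u_0)\big)+O_{L^2}(\|u\|_\infty^2\Gamma).
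\]
Only boundedly many derivatives occur here, so for large $d$ they are controlled by $\Gamma$. Since $||\xi|^{1/2}-1|\le|\xi+1|$, we may replace $|D|^{1/2}$ by $1$ and each $u_j$ by $v$, with the same error. The higher terms are $O(\|u\|_8^4+\delta^{30})$. This proves \eqref{veq}.

Let $B$ solve \eqref{nls}, with $B(T_1)\in H^3$. We use the standard $L^2$ theory \cite{Ca}. On an interval of length $\mathscr T$, the flow is Lipschitz on bounded sets of $L^2$, $\|B\|_{L^4L^\infty}\le C$, and $\|B\|_{L^\infty H^3}\le C\|B(T_1)\|_{H^3}$. Here $C$ depends only on $\mathscr T$ and the $L^2$ norm.

The packet $V$ on the right of \eqref{packet} solves $V_t=i\omega_0(D)V+\frac i2|V|^2V$, where
\[
\omega_0(\xi)=1-\tfrac12(\xi+1)-\tfrac18(\xi+1)^2,\qquad\big||\xi|^{1/2}-\omega_0(\xi)\big|\lesssim|\xi+1|^3 .
\]
Therefore
\[
\frac d{dt}\|v-V\|_{L^2}\lesssim\big(\|v\|_{L^\infty}^2+\|V\|_{L^\infty}^2\big)\|v-V\|_{L^2}+\|f\|_{L^2}+\epsilon^{7/2}\|B\|_{H^3}.
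\]
On an interval of length $\mathscr T\epsilon^{-2}$, Proposition \ref{str} shows that the coefficient has integral $O(1)$, and that $\int\|f\|_{L^2}\lesssim\sup\Gamma+\delta^3$. Also $\|W-v\|_{L^2}\lesssim\Gamma+\delta^3$. Gronwall's inequality and rescaling give
\[
\sup\|B^\epsilon-B\|_{L^2}\lesssim\|B^\epsilon(T_1)-B(T_1)\|_{L^2}+\epsilon\|B(T_1)\|_{H^3}+\delta^{-1}\sup\Gamma+\epsilon .
\]
For a general $B(T_1)$, apply this to its truncation at frequency $\epsilon^{-1/3}$, and use the Lipschitz bound for NLS. This proves (1) and \eqref{m3}.

\textbf{Step 3. The spectrum.} In case (2), let $\tilde B$ be the envelope of $v$. It is bounded in $H^1$, and is within $O(\epsilon)$ of $B^\epsilon$ in $L^2$. By \eqref{veq} and \eqref{gn}, it solves \eqref{nls} with an error $O(\epsilon)$ in $H^{-2}$.

The first variation of $\mathsf a$ is $\int\phi_2\psi_2\,\dot q+\phi_1\psi_1\,\dot{\bar q}$. The Volterra equations for the Jost solutions bound $\phi_1\psi_1$ and $\phi_2\psi_2$ in $L^2\cap L^\infty$, and $z=\phi_1\psi_2+\phi_2\psi_1$ in $L^\infty$, in terms of $\lambda$ and $\|q\|_{L^2}$. Moreover,
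\[
(\phi_1\psi_1)'=-2i\lambda\phi_1\psi_1+qz,\quad(\phi_2\psi_2)'=2i\lambda\phi_2\psi_2-\bar qz,\quad z'=2q\phi_2\psi_2-2\bar q\phi_1\psi_1 .
\]
So the gradient of $\mathsf a$ is bounded in $L^2$ on bounded sets of $L^2$, and in $H^2$ on bounded sets of $H^1$. It annihilates the vector field of \eqref{nls}. Thus $|\partial_T\mathsf a(\lambda;\tilde B)|\lesssim\epsilon$, and \eqref{m2} follows.
\end{proof}

\appendix
\section{Estimates of Singular Integrals}

The operator $C_k$ maps $L^{p_1}\times\dots\times L^{p_{k+1}}$ to $L^p$ when $1<p_i<\infty$ and $1/p=\sum1/p_i<1$; see \cite{CM,MS}. It also maps to $L^2$ when one argument is in $L^2$ and the others are in $L^\infty$; see \cite[Theorem B.1]{TW}. These facts give the H\"older bounds used above. It remains to prove \eqref{null}.

\begin{lemma}\label{trans}
Suppose the last operation in $\M$ is a product. There is a measure $\varsigma$ on $\mathbb R^m$, depending only on $\M$, the signs and $\delta$, of total variation $O(\log^C(1/\delta))$, such that
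\[
\Big\|\M(f_1,\dots,f_m)-\int\prod_{i=1}^mf_i^{h_i}\,d\varsigma(h)\Big\|_{L^1}\lesssim\delta^{20}
\]
for all holomorphic or antiholomorphic $f_i$, according to the signs, that are bounded in $H^4$.
\end{lemma}

\begin{proof}
On a single input, $H$ acts as $\pm i$, and we remove it. Every subexpression is bounded in $H^2$, and also in $L^{4/3}$ if its degree is at least two.

Let $\eta=\delta^{120}$. Restricting the integral defining $C_k$ to $\eta\le|h|\le\eta^{-1}$ gives an average of products of translates, of total mass $O(\log(1/\delta))$. The region $|h|<\eta$ contributes $O(\eta)$ in $L^2$, by the cancellation of $1/h$. For $k\ge1$, the region $|h|>\eta^{-1}$ contributes $O(\eta^{1/2})$ in $L^2$, because the average of $g_1$ is at most $|h|^{-1/2}\|g_1\|_{L^2}$. For $k=0$ it contributes $O(\eta^{1/4})$, by Young's inequality and $f\in L^{4/3}$.

Truncate the operators one at a time, from the outside in. At each stage the error is $O(\delta^{30})$ in $L^2$, and it is multiplied by at least one further factor, all such factors lying in $L^2\cap L^\infty$.
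\end{proof}

By Lemma \ref{trans}, it suffices to prove \eqref{null} for products of translates. A factor $\tau_i-\tau_j$ with opposite signs produces a translate of $\dd(u_j\bar u_l^h)$ or its conjugate, which is at most $\B_h$ in $L^2$. For equal signs we use
\[
|u_{j+1}u_l^h-u_ju_{l+1}^h|^2=|\dd(u_j\bar u_l^h)|^2-\dd|u_j|^2\,\dd|u_l^h|^2,
\]
which gives the bound $C(\B_h+\B_0)$. H\"older's inequality and Fubini's theorem now yield \eqref{null}.

\begin{thebibliography}{99}
\bibitem{AIT} T. Alazard, M. Ifrim, D. Tataru, \emph{A Morawetz inequality for water waves}, Amer. J. Math. 144 (2022).
\bibitem{AM} T. Alazard, G. M\'etivier, \emph{Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves}, Comm. PDE 34 (2009).
\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).
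\bibitem{Bo} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'ENS 14 (1981).
\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, AMS, 2003.
\bibitem{CM} R. Coifman, Y. Meyer, \emph{Au del\`a des op\'erateurs pseudo-diff\'erentiels}, Ast\'erisque 57 (1978).
\bibitem{DIP} Y. Deng, A. Ionescu, F. Pusateri, \emph{On the wave turbulence theory of 2D gravity waves, I: deterministic energy estimates}, arXiv:2211.10826.
\bibitem{Du} W.-P. D\"ull, \emph{Validity of the nonlinear Schr\"odinger approximation for the two-dimensional water wave problem with and without surface tension in the arc length formulation}, arXiv:1907.03014.
\bibitem{DZ} A. Dyachenko, V. Zakharov, \emph{Is free-surface hydrodynamics an integrable system?}, Phys. Lett. A 190 (1994).
\bibitem{HIT} J. Hunter, M. Ifrim, D. Tataru, \emph{Two dimensional water waves in holomorphic coordinates}, Comm. Math. Phys. 346 (2016).
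\bibitem{IPT} M. Ifrim, B. Pineau, D. Tataru, \emph{Rough global solutions for 3D gravity waves with nonlocalized data}, arXiv:2611.36584.
\bibitem{IT1} M. Ifrim, D. Tataru, \emph{The NLS approximation for two dimensional deep gravity waves}, arXiv:1809.05060.
\bibitem{IT2} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, arXiv:2205.12212.
\bibitem{IT3} M. Ifrim, D. Tataru, \emph{Long time solutions for 1D cubic dispersive equations, Part II: the focusing case}, arXiv:2210.17007.
\bibitem{MS} C. Muscalu, W. Schlag, \emph{Classical and Multilinear Harmonic Analysis}, Vol. II, Cambridge, 2013.
\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'ENS 42 (2009).
\bibitem{TW} N. Totz, S. Wu, \emph{A rigorous justification of the modulation approximation to the 2D full water wave problem}, Comm. Math. Phys. 310 (2012); arXiv:1101.0545.
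\bibitem{Wu1} S. Wu, \emph{Almost global wellposedness of the 2-D full water wave problem}, Invent. Math. 177 (2009).
\bibitem{Wu2} S. Wu, \emph{The quartic integrability and long time existence of steep water waves in 2D}, preprint, 2020.
\bibitem{Za} V. Zakharov, \emph{Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9 (1968).
\bibitem{ZS} V. Zakharov, A. Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Sov. Phys. JETP 34 (1972).
\bibitem{Zh} F. Zheng, \emph{Long-term regularity of 2D gravity water waves}, arXiv:2206.10350.
\end{thebibliography}

\end{document}
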